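\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{remark}
\newtheorem{exe}[teo]{Example}
\newtheorem{exes}[teo]{Examples}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\proj}{{\mathbb P}}
\newcommand{\hir}{{\mathbb F}}
\newcommand{\calo}{{\mathcal O}}
\newcommand{\tor}{\dashrightarrow}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ine}{Ine}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{On Castelnuovo's theorem in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every dimension, the group of birational transformations that fix pointwise a hypersurface of general type. On $\proj^n$, and on any rationally connected variety, this group is abelian. It is either cyclic of order bounded in terms of $n$, or a torus acting on the fibres of a conic bundle. The case $n=2$ is due to Castelnuovo and to Blanc, Pan and Vust.

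For rationally connected threefolds we prove that the optimal bound is $6$. We also construct Cremona transformations of $\proj^3$ of orders $4$ and $5$ that fix a surface of general type.

\noindent{\sc Keywords.} Cremona transformations, inertia groups, hypersurfaces of general type, adjoint linear systems, conic bundles.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\C$. Let $X$ be a smooth projective variety and $D\subset X$ a prime divisor. The \emph{inertia group} $\Ine(X,D)$ consists of the birational transformations of $X$ that are defined at a general point of $D$ and induce the identity on $D$. A \emph{conic bundle} is a dominant rational map $X\tor Z$ whose general fibre is an irreducible rational curve. The divisor $D$ is a \emph{section} (resp. a \emph{double section}) if it dominates $Z$ with degree $1$ (resp. $2$).

In 1892 Castelnuovo \cite{Cas} studied the plane Cremona transformations that fix a curve $D$ of geometric genus $>1$. Blanc, Pan and Vust \cite{BPV1} gave his theorem its final form: $\Ine(\proj^2,D)$ is either cyclic of order at most $3$, or conjugate to a group of de Jonqui\`eres transformations isomorphic to $\C(D)^*/\C(x)^*$, with $D$ hyperelliptic.

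We extend this to all dimensions. The divisor $D$ may have arbitrary singularities; it is \emph{of general type} if its desingularisations are.

\begin{teo}\label{teo1}
Let $X$ be a smooth projective variety of dimension $n\geq2$ and $D\subset X$ a prime divisor of general type. Exactly one of the following holds.
\begin{enumerate}
\item $\Ine(X,D)$ is finite cyclic.
\item $D$ is a double section of a conic bundle $X\tor Z$. This conic bundle is unique, $\Ine(X,D)$ acts trivially on $Z$, and $\Ine(X,D)\simeq\C(D)^*/\C(Z)^*$. The only non-trivial element of finite order is an involution.
\item $(X,D)$ is birational to $(D\times\proj^1,D\times\{\infty\})$, and $\Ine(X,D)\simeq\C(D)\rtimes\C(D)^*$.
\end{enumerate}
If $X$ is rationally connected, for instance if $X=\proj^n$, then {\rm(3)} does not occur, and in case {\rm(1)} the order is at most a constant $N(n)$ depending only on $n$.
\end{teo}

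Let $N(n)$ be the least such constant, so that $N(2)=3$ by \cite{BPV1}. We find the next value.

\begin{teo}\label{teo2}
Let $X$ be a smooth projective rationally connected threefold and $D\subset X$ an irreducible surface of general type. Every finite subgroup of $\Ine(X,D)$ is cyclic of order at most $6$. The order $6$ occurs, so that $N(3)=6$. Each of the orders $2,3,4,5$ occurs with $X=\proj^3$.
\end{teo}

Here are the examples. Singular or affine varieties stand for their smooth projective models.

\begin{exe}\label{exe2}
Let $h\in\C[x_1,\ldots,x_{n-1}]$ be general of even degree $>2n$. The hypersurface $y^2=h(x)$ is of general type and falls under case (2). The involution is $(x,y)\mapsto(x,h(x)/y)$.
\end{exe}

\begin{exes}\label{exes}
On each threefold $X_m$ below, multiplication of $t$ by a primitive $m$-th root of unity fixes the surface $D=\{t=0\}$:
\[
\begin{array}{lll}
X_3:& t^3+ux^3=(u+1)(u+h(p)^3)&\text{in }\C^4,\\[2pt]
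X_4:& w^2=4t^4+\big((x^2+y^2)^2-1\big)\big((x^2-y^2)^2-1\big)&\text{in }\C^4,\\[2pt]
X_5:& t^5+ux^5=u^2+u(y^5-5y^3z+5yz^2)+z^5&\text{in }\proj(1,1,2,2,5),\\[2pt]
X_6:& t^6=w^2+z^5+x^7+1&\text{in }\C^4.
\end{array}
\]
Here $h\in\C(p)$ is general of large degree, and $x,y,z,t,u$ have weights $1,1,2,2,5$ on $X_5$. We show in \S\ref{ssec:ex} that $D$ is always of general type, that $X_3$, $X_4$, $X_5$ are rational, and that $X_6$ is rationally connected.
\end{exes}

In higher dimension, the closest earlier work known to us is that of Prokhorov \cite{Pr3}. He uses the equivariant minimal model program to give a rough classification of the birational involutions of $\proj^3$ that fix a non-uniruled surface. That approach starts from a finite group. To treat the whole inertia group we return to Castelnuovo's idea that adjoint systems are covariant. We replace his successive adjoints by the systems $|k(K_X+D)|$, which are used for plane curves in \cite{BPV2}. Our use of pseudo-effective thresholds is in the spirit of \cite{DHP}, and the passage from boundedness of Fano varieties \cite{Bir} to bounds on finite groups follows Prokhorov and Shramov \cite{PS}.

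For Theorem \ref{teo2} we pass to the quotient of $X$ by the group. Prokhorov's results on Fano threefolds of large index \cite{Pr1,Pr2} show that, if the order is at least $7$, then $D$ is a double section of a conic bundle on this quotient. We then construct a pluricanonical form on $X$, which is absurd.

The last section shows that $N(2k)$ grows at least doubly exponentially, and that for $n\geq 3$ conic bundles cannot be replaced by de Jonqui\`eres transformations. Two points are not settled here: we have no explicit upper bound for $N(n)$ when $n\geq4$, and we do not know whether the order $6$ occurs on $\proj^3$ itself.

\section{Adjoint systems}

Let $X$ and $D$ be as in Theorem \ref{teo1}. Exceptional divisors over a smooth variety are ruled, whereas $D$ is not uniruled. Hence $D$ appears as a divisor on every smooth projective model of $X$; we denote it by the same letter. The group $\Ine(X,D)$ depends only on $\C(X)$ and on the valuation $v_D$. We may therefore assume that $D$ is smooth.

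By a \emph{valuation} we mean a divisorial valuation with value group $\Z$. Its restriction to a subfield containing $\C$ is either trivial or a positive multiple of a valuation. We write $A_X(v)$ for the log discrepancy of $v$, and refer to \cite{KM} for singularities of pairs.

A \emph{$\Q$-form} on $X$ is a non-zero $n$-form $\omega$, defined over a finite extension of $\C(X)$, such that some power $\omega^k$ is a rational $k$-canonical form on $X$. Put
\[a_v(\omega)=1+\tfrac1k\ord_v(\omega^k).\]
If $\dv\omega\geq-\Delta$ on $X$, then $a_v(\omega)\geq A_X(v)-v(\Delta)$. If $a_v(\omega)\geq1$ for all $v$, we call $\omega$ \emph{regular}; a rationally connected variety has no regular $\Q$-form. If $w$ is a valuation of a finite extension of $\C(X)$ that restricts to $ev$, the Hurwitz formula reads
\begin{equation}\label{hur}
a_w(\omega)=e\,a_v(\omega).
\end{equation}
Thus $a_v$ makes sense for all algebraic $n$-forms, once $v$ is extended to an algebraic closure of $\C(X)$.

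\begin{lem}\label{lemlog}
Let $X\tor Z$ be dominant with $\dim Z=n-1$, let $\eta$ be a $\Q$-form on $Z$, and let $u$ be algebraic over $\C(X)$ but not over $\C(Z)$. If a valuation $w$ of $\C(X)$ restricts to $rv$ on $\C(Z)$, with $r\geq 1$, then
\[a_w(\eta\wedge\dlog u)\geq r\,a_v(\eta).\]
\end{lem}
\begin{proof}
Write $\eta=h\dlog x_1\wedge\cdots\wedge\dlog x_{n-1}$, where $v(x_1)=1$ and the other $x_i$ are units whose residues are algebraically independent. Then $a_v(\eta)=v(h)$. A wedge product of logarithmic differentials has at most a simple pole along any divisor, so $a_w(\eta\wedge\dlog u)\geq w(h)$.
\end{proof}

Since $D$ is smooth, $A_X(v)-v(D)\geq1$ for all $v\neq v_D$. The non-zero sections of $k(K_X+D)$ are therefore the rational $k$-canonical forms $\omega^k$ with $a_{v_D}(\omega)\geq0$ and $a_v(\omega)\geq1$ for $v\neq v_D$. This description does not depend on the model. So $\Ine(X,D)$ acts on these spaces of sections, and preserves the subfield of $\C(X)$ formed by the quotients of two sections of the same degree. We call it the \emph{adjoint field} of $D$.

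Suppose that $D$ is a double section of a conic bundle $X\tor Z$, and write $\C(D)=\C(Z)(\sqrt F)$. For a valuation $v$ of $\C(Z)$, let $\eps(v)\in\{0,1\}$ be the parity of $v(F)$. On the geometric generic fibre, let $\theta$ be the $1$-form with simple poles of residues $1$ and $-1$ at the two points of $D$. It is a logarithmic differential, and $\sqrt F\,\theta$ is defined over $\C(Z)$.

\begin{lem}\label{lemtheta}
With $\eta,w,r,v$ as in Lemma \ref{lemlog}, we have
\[a_w(\eta\wedge\theta)\geq1+r\big(a_v(\eta)-1+\tfrac12\eps(v)\big).\]
\end{lem}
\begin{proof}
Changing $\eta$ changes both sides by the same amount. So we may take $\eta=\sqrt F\,\eta'$, where $\eta'$ is a rational form on $Z$ chosen so that $a_v(\eta)=1-\eps(v)/2$. Then $\eta\wedge\theta$ is a rational form on $X$. Thus $a_w(\eta\wedge\theta)$ is an integer, which is positive by Lemma \ref{lemlog}.
\end{proof}

\begin{pro}\label{profield}
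If $D$ is a double section of a conic bundle $X\tor Z$, its adjoint field is $\C(Z)$.
\end{pro}
\begin{proof}
We may assume that $X\to Z$ is a morphism. Then $K_X+D$ has degree $0$ on the general fibre, so the adjoint field is contained in $\C(Z)$.

Conversely, as $D$ is of general type, any $h\in\C(Z)^*$ is a quotient $s_1/s_2$ of regular pluricanonical forms on $D$. Multiplying both by the conjugate of $s_2$ over $Z$, we may assume that $s_i=\eta_i^k$, where $k$ is even and $\eta_i^k$ is a rational $k$-canonical form on $Z$. By \eqref{hur} we have $a_v(\eta_i)\geq1-\eps(v)/2$ for all $v$. By Lemma \ref{lemtheta}, the forms $(\eta_i\wedge\theta)^k$ are sections of $k(K_X+D)$. Their quotient is $h$.
\end{proof}

We now show that the adjoint field is $\C(X)$ unless $D$ is a section or a double section of a conic bundle. Let $\vol(D)>0$ be the volume of the canonical divisor of a smooth model of $D$. Suppose that $D$ lies on a normal projective variety $V$, that $\Delta\geq0$ does not contain $D$, and that $K_V+D+\Delta$ is $\Q$-Cartier. The different is effective \cite[Prop.~4.5]{Kol}, so on the normalisation $D^\nu$ we have
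\begin{equation}\label{adj}
\vol\big((K_V+D+\Delta)|_{D^\nu}\big)\geq\vol(D).
\end{equation}

We use the minimal model program of \cite{BCHM}. The divisors that it contracts are uniruled \cite{Kaw}, so it never contracts $D$. If it ends with a Mori fibre space, then $D$ dominates the base: every point lies on a contracted rational curve, and otherwise these curves would cover $D$.

\begin{lem}\label{lemmmp}
Let $t\in\Q\cap(0,1)$, and suppose that $K_X+tD$ is not pseudo-effective. Then $X$ is birational to a terminal $\Q$-factorial Mori fibre space $X'\to Z$ on which $K_{X'}+\tau D\equiv_Z0$ for some $\tau>t$. If the general fibre $V$ is a curve, then $\tau=2/(D\cdot V)$. Otherwise $\tau<1$.
\end{lem}
\begin{proof}
Run a $(K_X+tD)$-minimal model program with scaling. The pair $(X,tD)$ is terminal and $D$ is not contracted, so $X'$ is terminal. As $D$ dominates $Z$ and the relative Picard number is $1$, the number $\tau>t$ exists. If $\dim V\geq2$, the components of $D|_V$ are of general type, because $D$ is. By \eqref{adj}, the divisor $K_V+D|_V\equiv(1-\tau)D|_V$ is big on each of them, so $\tau<1$.
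\end{proof}

By Birkar's theorem \cite[Thm.~1.1]{Bir}, terminal Fano varieties of dimension $\leq n$ form a bounded family. We fix integers $\ell$ and $d$, depending only on $n$, such that $-\ell K_V$ is very ample of degree $\leq d$ for every such variety $V$.

\begin{pro}\label{probig}
Either $K_X+D$ is big, or $D$ is a section or a double section of a conic bundle.
\end{pro}
\begin{proof}
Put $t=d/(d+1)$. Suppose first that $K_X+tD$ is not pseudo-effective, and apply Lemma \ref{lemmmp}. A general curve section $C$ of $V$, embedded by $|-\ell K_V|$, lies in the smooth locus. So $\tau=(-K_V\cdot C)/(D\cdot C)$ is a quotient of positive integers with numerator $\leq d$. Since $\tau>t$, this forces $\tau\geq1$. Hence $V$ is a curve and $D\cdot V\in\{1,2\}$.

Suppose now that $K_X+tD$ is pseudo-effective. Let $A$ be an effective ample $\Q$-divisor not containing $D$. For small $\delta>0$, the divisor $D+A=(1-\delta)D+(A+\delta D)$ is $\Q$-linearly equivalent to a klt boundary. So the big divisor $K_X+D+A$ has a minimal model $X'$. Its transform $L$ is nef, and $L-(1-t)D$ is pseudo-effective. By \eqref{adj},
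\[\vol(K_X+D+A)=L^n\geq(1-t)\,L^{n-1}\cdot D\geq(1-t)\vol(D).\]
Letting $A$ tend to $0$, we see that $K_X+D$ is big.
\end{proof}

\section{Proof of the theorem in arbitrary dimension}

We prove Theorem \ref{teo1}. Put $G=\Ine(X,D)$, and consider the three cases of Proposition \ref{probig}.

Suppose that $D$ is a section of a conic bundle $X\tor Z$. Then $Z$ is birational to $D$, hence not uniruled, and every birational transformation of $X$ permutes the fibres. The group $G$ acts trivially on $Z$, so it is the stabiliser of a point in ${\rm PGL}(2,\C(D))$. This is case (3), and $X$ is not rationally connected.

Suppose that $D$ is a double section. By Proposition \ref{profield}, the conic bundle is unique and $G$ preserves $\C(Z)$. It acts trivially on this field, which embeds in $\C(D)$. So $G$ is the group of automorphisms of the generic fibre that fix its two conjugate points on $D$. Such an automorphism is determined by its multiplier $\lambda\in\C(D)^*$ at one of these points, and it is defined over $\C(Z)$ exactly when $\lambda$ has norm $1$. By Hilbert's Theorem 90 we get $G\simeq\C(D)^*/\C(Z)^*$. The roots of unity of norm $1$ are $\pm1$. This is case (2).

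Suppose that $K_X+D$ is big. For suitable $k$, the system $|k(K_X+D)|$ maps $X$ birationally onto a variety on which $G$ acts by projective transformations. By functorial resolution, first of this variety and then of $D$, we may assume that $G$ acts biregularly on $X$, with $X$ and $D$ smooth. Then $X\setminus D$ is of logarithmic general type, so its automorphism group is finite \cite[Thm.~11.12]{Iit}. The finite group $G$ acts faithfully on the normal line at a general point of $D$, and is therefore cyclic. This is case (1).

The three cases exclude one another, as the groups are respectively non-abelian, infinite abelian and finite.

\medskip

It remains to bound $m=|G|$ when $X$ is rationally connected and $3\leq m<\infty$. A $G$-equivariant minimal model program (see \cite{Pr3,PS}) gives an equivariant fibration $X'\to Z$ whose general fibre $V$ is a terminal Fano variety. As before, $D$ is not contracted and dominates $Z$. So $G$ acts trivially on $Z$, acts faithfully on $V$, and fixes $D\cap V$. If $V$ were a curve, $D\cap V$ would have at most two points and $G$ would be infinite. Hence $\dim V\geq2$, and any component $D_1$ of $D\cap V$ is of general type.

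The variety $V$ is rationally connected \cite{Zha}, and $\Ine(V,D_1)$ contains an element of finite order $m\geq3$. By what we have just proved, $\Ine(V,D_1)$ is finite. Embed $V$ in $\proj^M$ by $|-\ell K_V|$, so that $M\leq d+n$, and let $\Lambda$ be the linear span of $D_1$. Let $H(V,\Lambda)$ be the group of projective transformations that preserve $V$ and fix $\Lambda$ pointwise. As $D_1$ is irreducible, it lies in a single eigenspace of a generator of $G$. Thus
\[G\subset H(V,\Lambda)\subset\Ine(V,D_1).\]
The pairs formed by a subvariety of $\proj^M$ of degree $\leq d$ and a linear subspace are parametrised by a scheme of finite type. The groups $H(V,\Lambda)$ are fibres of a group scheme of finite type over it. Those that are finite therefore have order bounded in terms of $n$. \qed

\section{Proof of the theorem in dimension three}

In \S\S\ref{ssec:quot}--\ref{ssec:one} we assume that $X$ is a rationally connected threefold and that $G\subset\Ine(X,D)$ is finite of order $m\geq7$. The group $G$ is cyclic by Theorem \ref{teo1}. We shall reach a contradiction by constructing a regular $\Q$-form on $X$.

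\subsection{The quotient}\label{ssec:quot}
Let $Y$ be a smooth projective model of $\C(X)^G$. The valuation $v_D$ has ramification index $m$ over $\C(Y)$, with no residue extension. So $D$ is birational to a divisor on $Y$, which we still call $D$ and may assume smooth.

We need the following facts. Let $V$ be a terminal $\Q$-factorial Fano threefold of Picard number $1$. Let $A$ be the ample generator of its class group modulo torsion, write $-K_V\equiv qA$, and put $g(V)=h^0(-K_V)-2$.
\begin{itemize}
\item[(P1)] If $q\geq9$, then $q$ is one of $9,11,13,17,19$, and $A^3$ is at most $\frac1{20},\frac1{30},\frac1{60},\frac1{210},\frac1{420}$ respectively. If $q=13$ and $A^3=\frac1{60}$, then $V\simeq\proj(1,3,4,5)$. See \cite[Thm.~1.4, Prop.~3.6]{Pr1}.
\item[(P2)] If $q=8$ and $g(V)>10$, then $V$ is a sextic in $\proj(1,2,3,3,5)$ or a hypersurface of degree $10$ in $\proj(1,2,3,5,7)$, so that $A^3\leq\frac1{15}$. If $q=7$ and $g(V)>17$, then $V\simeq\proj(1,1,2,3)$. See \cite[Thm.~1.2]{Pr2}.
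\item[(P3)] We have $g(V)\geq\frac12(-K_V)^3-3$. Indeed, Riemann--Roch gives $g(V)=\frac12(-K_V)^3+1-\sum\frac{b(r-b)}{2r}$, the sum being over the basket of $V$. Each term is at most $\frac r8\leq\frac16(r-\frac1r)$, and $\sum(r-\frac1r)\leq24$; see \cite[\S2]{Pr1}.
\end{itemize}

\begin{lem}
The surface $D$ is a double section of a conic bundle $Y\tor S$ over a rational surface.
\end{lem}
\begin{proof}
Choose $X$ so that $\pi:X\to Y$ is a morphism. By \eqref{hur} and $m\geq7$, the divisor $K_X-\pi^*(K_Y+\frac67D)$ is effective. Hence $K_Y+\frac67D$ is not pseudo-effective, and Lemma \ref{lemmmp} applies to $Y$, with $\tau>\frac67$.

If $\dim V=1$, then $D\cdot V\leq2$. The base is a rational surface, so $D$ is not a section, and we are done. If $\dim V=2$, the smooth del Pezzo surface $V$ contains a curve $C$ with $-K_V\cdot C\leq3$. Then $\tau=(-K_V\cdot C)/(D\cdot C)<1$ gives $\tau\leq\frac34$, which is false.

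If $\dim V=3$, then $D\equiv(q+h)A$ for an integer $h\geq1$, and $\tau>\frac67$ means $q>6h$. By \eqref{adj},
\[h^2(q+h)A^3\geq\vol(D)\geq1.\]
For $q\geq9$, (P1) leaves only $V=\proj(1,3,4,5)$ with $\deg D=15$. The equation of $D$ then has degree $\leq3$ in the last two variables. So $D$ is covered by curves of genus $\leq1$, which is impossible.

For $q=7,8$ we have $h=1$ and $A^3\geq1/(q+1)$, whence $g(V)>18$ by (P3). By (P2), $V=\proj(1,1,2,3)$ and $\deg D=8$. The equation of $D$ has degree $\leq2$ in the last variable, and exactly $2$ as $D$ is not uniruled. The projection to $\proj(1,1,2)$ is the required conic bundle.
\end{proof}

Write $\C(D)=\C(S)(\sqrt F)$, and define $\eps$ and $\theta$ as in \S2. On a smooth model $S$, let $R=\sum\eps(\Gamma)\Gamma$ be the branch curve. On $\hir_2$, let $\sigma$ be the negative section, $f$ a fibre, and $H=\sigma+2f$.

\begin{lem}\label{lemplanes}
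We can choose $S$ smooth and projective, with $(S,\frac12R)$ klt, so that one of the following holds:
\begin{enumerate}
\item[(i)] $K_S+cR$ is big for all $c>\frac13$;
\item[(ii)] $S=\proj^2$ and $\deg R=8$;
\item[(iii)] $S=\hir_2$ and $R=\sigma+R_0$, where $R_0\sim5H$ is disjoint from $\sigma$.
\end{enumerate}
In all cases $K_S+\frac25R$ is $\Q$-effective.
\end{lem}
\begin{proof}
Let $D_0$ be the minimal model of $D$. Blow up the isolated fixed points of the covering involution on $D_0$, and let $S'$ be the quotient. It is smooth, with smooth branch curve $R'_0+\sum N_i$, where the $(-2)$-curves $N_i$ come from the isolated fixed points. The divisors $P'=2K_{S'}+R_0'$ and $2K_{D_0}$ have the same pull-back. So $P'$ is nef and big, $P'^2=2K_{D_0}^2$ is even, and $P'\cdot N_i=0$. If $K_{S'}+P'=3K_{S'}+R'_0$ is pseudo-effective, then (i) holds on $S'$.

Otherwise, contract successively the $(-1)$-curves orthogonal to $P'$. We obtain a smooth surface $S$ such that $P'$ is the pull-back of $P=2K_S+R_0$, where $R_0$ is the image of $R'_0$. In particular $(S,\frac12R_0)$ is klt. The divisor $K_S+P$ is not nef, and it is non-negative on every $(-1)$-curve. By the cone theorem, either $S=\proj^2$ and $\deg P\leq2$, or $S=\hir_e$ and $P$ has degree $1$ on a fibre.

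In the first case $\deg P=2$, as $P^2$ is even, and all the $N_i$ have been contracted. This gives (ii). In the second case $R_0$ has odd degree $5$ on a fibre, so some $N_i$ has not been contracted. Its image is orthogonal to $P$, so it is the negative section, and $1\leq e\leq2$. As $P^2=e$ is even, we get $e=2$ and $P=H$. This gives (iii). The last assertion is immediate in each case.
\end{proof}

We fix such a surface $S$. For a $\Q$-divisor $E$ on $S$, let $E_v$ be its coefficient at $v$ if $v$ is a curve of $S$, and $0$ if $v$ is exceptional.

\begin{lem}\label{lemeta}
Let $c\in\Q\cap(0,\frac12)$. Let $E\geq0$ be a $\Q$-divisor of multiplicity $\leq1-2c$ at every point, such that $K_S+cR+E$ is $\Q$-effective. Then there is a $\Q$-form $\eta$ on $S$ with $a_v(\eta)\geq1-c\,\eps(v)-E_v$ for all $v$.
\end{lem}
\begin{proof}
Take $\eta$ with $\dv\eta\geq-cR-E$. Only exceptional $v$ need checking. The number $A_S(v)-\frac12v(R)$ is positive and congruent to $\frac12\eps(v)$ modulo $\Z$, hence at least $1-\frac12\eps(v)$. The divisor $E/(1-2c)$ has multiplicities $\leq1$, so $A_S(v)-v(E)/(1-2c)\geq1$. Add these two inequalities with weights $2c$ and $1-2c$.
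\end{proof}

Over the geometric generic point of $S$, the map $X\tor Y$ is a cyclic cover of $\proj^1$ of degree $m$. It is totally ramified at the two points of $D$. Let $\beta$ be the number of other branch points. We can write $\C(X)=\C(Y)(t)$, where $t^m\in\C(Y)$ has a simple zero along $D$. Since a principal divisor has degree $0$ and $m$ does not divide $2$, we have $\beta\geq1$.

\subsection{The case $\beta\geq2$}
Put $c=\frac{m-1}{2m}>\frac25$. Lemma \ref{lemeta}, with $E=0$, gives $\eta$ such that $a_v(\eta)\geq1-c\,\eps(v)$ for all $v$. For $i\neq j$, let $\theta_{ij}$ be the logarithmic differential with residues $1$ and $-1$ at the $i$-th and $j$-th of the $\beta$ points. The geometric mean $\Theta$ of the forms $\eta\wedge\theta_{ij}$ is a $\Q$-form on $Y$. Put
\[\omega=(\eta\wedge\theta)^{1-1/m}\,\Theta^{1/m}.\]
Let $w$ be a valuation of $\C(Y)$ that restricts to $rv$ on $\C(S)$, with $r\geq1$. By Lemma \ref{lemlog} we have $a_w(\Theta)\geq1+r(a_v(\eta)-1)$. With Lemma \ref{lemtheta}, this gives
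\[a_w(\omega)\geq1+r\big(a_v(\eta)-1+c\,\eps(v)\big)\geq1.\]
If $w$ is trivial on $\C(S)$, then $a_w(\omega)$ equals $\frac1m$ along $D$, equals $1-\frac2{m\beta}\geq\frac12$ along the other branch divisors, and equals $1$ otherwise. By \eqref{hur}, $\omega$ is regular on $X$, a contradiction.

\subsection{The case $\beta=1$}\label{ssec:one}
The remaining branch point is defined over $\C(S)$, and we put it at infinity. Then $\C(Y)=\C(S)(W)$, with $D$ given by $W^2=F$. After multiplying $t$ by an element of $\C(Y)$, we have
\[W^2=F+g\,t^m\qquad\text{for some }g\in\C(S)^*.\]
Put $s=\frac12-\frac1m$ and $\phi=F^sg^{1/m}$. For a valuation $v$ of $\C(S)$, let $\delta(v)$ be the fractional part of $v(\phi)$. Call $v$ \emph{special} if $\eps(v)=1$ and $\delta(v)<s$, and set
\[b(v)=\begin{cases}\delta(v)&\text{if $v$ is not special,}\\ 4/7&\text{if $v$ is special and $m=7$,}\\ 1/2&\text{if $v$ is special and $m\geq8$.}\end{cases}\]

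\begin{lem}\label{lemb}
There is no $\Q$-form $\eta$ on $S$ with $a_v(\eta)\geq1-b(v)$ for all $v$.
\end{lem}
\begin{proof}
Given such a form, put $u=gt^m/F$, so that $1+u=W^2/F$, and
\[\omega=u^{1/m}(1+u)^{-1/2}\,\eta\wedge\dlog u=u^{1/m-1}(1+u)^{1/2}\,\eta\wedge\dlog(1+u).\]
We show that $\omega$ is regular on $X$. Up to a constant it equals $\phi\,\eta\wedge dt/W$, and $dt/W$ is regular on the generic fibre. So we need only consider a valuation $w$ of $\C(X)$ that restricts to $rv$ on $\C(S)$ with $r\geq1$. Lemma \ref{lemlog} gives $a_w(\omega)\geq r(1-b(v))+\psi$, where
\[\psi=\begin{cases}w(u)/m&\text{if }w(1+u)=0,\\ -s\,w(u)&\text{if }w(1+u)<0,\\ w(1+u)/2&\text{if }w(1+u)>0.\end{cases}\]
In all cases $\psi\geq0$. Since $u^{1/m}(1+u)^{-1/2}=\phi\,t/W$, we also have $\psi\equiv r\delta(v)$ modulo $\Z$.

If $v$ is not special, $r(1-\delta(v))+\psi$ is thus a positive integer. Let $v$ be special. If $r=1$, then $w(1+u)$ is odd, so $\psi\geq s>\delta(v)$, and hence $\psi\geq1$. If $r\geq3$, or if $r=2$ and $m\geq8$, then $r(1-b(v))\geq1$. If $r=2$ and $m=7$, then $\delta(v)\in\{\frac1{14},\frac3{14}\}$, so $\psi\geq\frac17$, while $r(1-b(v))=\frac67$. Thus $a_w(\omega)\geq1$ in every case.
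\end{proof}

We now construct such a form $\eta$. Consider the effective divisor
\[E=\sum_\Gamma\big(b(\Gamma)-s\,\eps(\Gamma)\big)\Gamma\]
on $S$. Its coefficient at a non-special curve lies in $\frac1m\Z\cap[0,1)$. At a special curve it is $\frac3{14}$ if $m=7$, and $\frac1m$ otherwise. By Lemma \ref{lemeta}, it suffices to find $E'$ such that
\begin{equation}\label{goal}
0\leq E'\leq E,\qquad {\rm mult}_p\,E'\leq\tfrac2m\ \text{ for all }p,\qquad K_S+sR+E'\text{ is $\Q$-effective.}
\end{equation}
Note that $\sum\delta(\Gamma)\Gamma$, the fractional part of $\dv\phi$, is numerically equivalent to an integral divisor. We go through the cases of Lemma \ref{lemplanes}.

\medskip
\emph{Case} (i). As $s\geq\frac5{14}>\frac13$, we take $E'=0$.

\medskip
\emph{Case} (ii). If $m\geq8$, then $8s\geq3$ and we take $E'=0$. If $m=7$, then $\deg sR=\frac{20}7$ is not an integer, so $E\neq0$. We take $E'=\Gamma/(7\deg\Gamma)$ for a component $\Gamma$ of $E$.

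\medskip
\emph{Case} (iii). Define degrees by intersection with $H$. Then $\sigma$ has degree $0$ and a fibre has degree $1$. Any other irreducible curve $\Gamma$, which we call \emph{horizontal}, has multiplicities at most $\Gamma\cdot f\leq\frac12\deg\Gamma$. We have
\[K_S+sR\equiv\tfrac{m-6}m\,\sigma-\lambda f,\qquad\text{where }\lambda=\tfrac{10-m}m.\]
If $m\geq10$ we take $E'=0$. Otherwise, the last condition of \eqref{goal} holds for any effective $E'$ of degree $\lambda$. Let $E_0$ be $E$ with the component $\sigma$ removed.

If some component of $R_0$ is special, then, its degree being at least $2$, the horizontal part of $E_0$ has degree $\geq\lambda$. Whenever the horizontal part has degree $\geq\lambda$, we take for $E'$ its multiple of degree $\lambda$, whose multiplicities are at most $\frac\lambda2\leq\frac2m$.

We may thus assume that the horizontal part has degree $<\lambda$ and that no component of $R_0$ is special. Then
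\[\Delta:=sR_0+E_0=\sum_{\Gamma\neq\sigma}\delta(\Gamma)\Gamma\]
has integral degree. Since $\deg sR_0=4-\lambda$, we get $\deg E_0\in\lambda+\Z_{\geq0}$. If $m=8$ or $9$, then $\lambda\leq\frac2m$, and the multiple of $E_0$ of degree $\lambda$ satisfies \eqref{goal}.

Let $m=7$, so that $\lambda=\frac37$. If $\deg E_0\geq\frac{10}7$, the fibres in $E_0$ have coefficients in $\{\frac17,\ldots,\frac67\}$ with sum $>1$. So we can take $E'=\frac17(f_1+f_2+f_3)$ or $E'=\frac27f_1+\frac17f_2$, with distinct fibres $f_i$.

There remains the case $m=7$, $\deg E_0=\frac37$, in which we construct $\eta$ directly. Here $\deg\Delta=4$, so $K_S+\Delta\equiv\gamma\sigma$, where $\gamma=(K_S+\Delta)\cdot f\geq-\frac3{14}$. The divisor $\dv\phi-\Delta+\gamma\sigma$ is numerically equivalent to $K_S$. It is integral away from $\sigma$, and intersecting with $f$ shows that it is integral. So it is the divisor of a rational $2$-form $\eta'$. The $\Q$-form $\eta=\eta'/\phi$ satisfies
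\[\dv\eta\geq-\Delta-\tfrac3{14}\sigma,\qquad a_v(\eta)\equiv-\delta(v)\pmod\Z.\]
We claim that $(S,\Delta+\frac3{14}\sigma)$ is klt. This gives $a_v(\eta)>0$, and therefore $a_v(\eta)\geq1-\delta(v)\geq1-b(v)$ for all $v$, as required.

At a point of $\sigma$, the multiplicity of $\Delta+\frac3{14}\sigma$ is at most $\frac37+\frac3{14}<1$. Away from $\sigma$, it suffices by convexity to treat $\frac5{14}R_0+\frac37\Gamma/\deg\Gamma$ for an irreducible curve $\Gamma\neq\sigma$. If $\Gamma$ is horizontal, this divisor equals
\[\tfrac57\big(\tfrac12R_0\big)+\tfrac27\big(\tfrac32\Gamma/\deg\Gamma\big).\]
Both divisors in brackets are klt, the second having multiplicities $\leq\frac34$. If $\Gamma=f$ is a fibre, the divisor is at most
\[\tfrac47\big(\tfrac12R_0\big)+\tfrac37\big(f+\tfrac15R_0\big).\]
The pair $(S,f+\frac15R_0)$ is log canonical by inversion of adjunction, because $f\not\subset R_0$ and $R_0\cdot f=5$. This proves the claim.

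In every case we have contradicted Lemma \ref{lemb}. Hence $m\leq6$.

\subsection{The examples}\label{ssec:ex}
We finish the proof of Theorem \ref{teo2} by checking Examples \ref{exes}; the order $2$ is given by Example \ref{exe2}. When $X_m$ is rational, $D$ becomes a surface in $\proj^3$, as explained at the start of \S2.

\medskip
\emph{Order $6$.} The threefold $X_6$ is an open subset of a Fermat hypersurface of degree $210$ in $\proj(1,30,35,42,105)$. The weights add up to $213$, so this is a Fano variety with quotient singularities. It is rationally connected by \cite{Zha}. The surface $D$ is birational to $\{w^2+z^5+x^7y^3+y^{10}=0\}\subset\proj(1,1,2,5)$. This surface has canonical sheaf $\calo(1)$ and a single singular point, of type $E_8$. So it is of general type.

\medskip
\emph{Order $5$.} The equation of $X_5$ can be written
\begin{equation}\label{norm}
\prod_{\xi^5=u}(t+x\xi)=\prod_{\xi^5=u}(z+y\xi+\xi^2).
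\end{equation}
The surface $D$ has degree $10$ in $\proj(1,1,2,5)$ and avoids the singular points of this space. On $u=0$ it is singular only where $z=x^5-y^5=0$, with local equation $uu'+z^5=0$. On $u\neq0$ it is \'etale locally isomorphic to $x^5=\prod_{\xi^5=1}(z+y\xi+\xi^2)$, and no three of these five lines are concurrent. So $D$ has only $A_4$ singularities, and it is of general type.

To parametrise $X_5$, let $\zeta$ be a primitive fifth root of unity, and consider the equations
\begin{equation}\label{ric}
t-\zeta^kz=r_k\,(\zeta^{k-1}y-x+\zeta^{k-2}r_{k-1}),\qquad k\in\Z/5.
\end{equation}
Put $r_k=\sum_{j\in\Z/5}\rho_j\zeta^{jk}$. The right-hand side becomes $\sum_je_j\zeta^{jk}$, where
\[e_j=-x\rho_j+\zeta^{-1}y\rho_{j-1}+\zeta^{-2}\sum_{a+b=j-1}\zeta^{-b}\rho_a\rho_b.\]
So \eqref{ric} means that $t=e_0$, $z=-e_1$ and $e_2=e_3=e_4=0$. The last three equations are affine linear in $(x,y,\rho_0)$. At $(\rho_1,\ldots,\rho_4)=(1,0,1,0)$ they read
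\[\zeta y+(1+\zeta^{-1})\rho_0+\zeta^{-3}=0,\qquad x=\zeta^2,\qquad \zeta y+(1+\zeta^{-3})\rho_0=0.\]
This system has a unique solution, with $\rho_0=1/(1-\zeta^2)$. There $x\neq0$, and all $r_k\neq0$ since $\rho_0$ is not an algebraic integer. Thus $x,y,z,t$, the $r_k$ and $u:=\prod r_k$ are homogeneous rational functions of $\rho_1,\ldots,\rho_4$, with $ux\neq0$.

At a general point, define $\mu_k$ for $k\in\Z$ by $\mu_0=1$ and $\mu_{k-1}=r_k\mu_k$, and put $M(\xi)=\sum_{k=0}^4\mu_k\xi^k$. Then \eqref{ric} says that
\[(t+x\xi)\,M(\xi)=(z+y\xi+\xi^2)\,M(\zeta\xi)\qquad\text{whenever }\xi^5=u.\]
This is a cyclic linear system for the five values of $M$. It has a non-zero solution, so its determinant vanishes, which is \eqref{norm}. As $x\neq0$, at most one coefficient $t+x\xi$ vanishes, so the system has rank $4$. Hence $(x,y,z,t,u)$ determines $M$, and so the $r_k$ and the $\rho_j$. We have obtained a generically injective $\C^*$-equivariant rational map from $\C^4$ to the affine cone over $X_5$, which is irreducible of dimension $4$. So $X_5$ is birational to $\proj^3$.

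\medskip
\emph{Order $4$.} The surface $D$ is the double plane branched along the four conics $x^2\pm y^2\pm1=0$. This octic has twelve tacnodes and no other singularity, so $D$ is of general type. On $X_4$ put
\[\alpha=\frac{w+2t^2}{(x^2+y^2)^2-1},\qquad\rho=\frac{\alpha+1}{\alpha-1},\qquad c=\rho-\rho^{-1}.\]
Eliminating $w$ gives $ct^2=x^4+y^4-1+(\rho+\rho^{-1})x^2y^2$, that is,
\[c\,(t-y)(t+y)=(x^2+\rho y^2+1)(x^2+\rho^{-1}y^2-1).\]
Put $\mu=(x^2+\rho y^2+1)/(t-y)$. Eliminating $t$ gives
\[c\,(x^2+\rho y^2+1)+2c\mu y=\mu^2(x^2+\rho^{-1}y^2-1).\]
So $\C(X_4)$ is the function field of a conic over $\C(\rho,\mu)$. After multiplication by $c+\mu^2$, its equation is
\[(c+\mu^2+c\mu y)^2=ax^2+by^2,\qquad a=\mu^4-c^2,\quad b=(\mu^4-c^2\rho^2)/\rho.\]
The polynomials $a,b\in\C(\rho)[\mu]$ are square-free and coprime. Modulo a prime factor of $a$, the element $c=\pm\mu^2$ is a square, and so is $b=-c^3$. Modulo a prime factor of $b$, the element $c\rho=\pm\mu^2$ is a square, and so is $a=c^3\rho$. The quaternion algebra $(a,b)$ is therefore unramified on the affine line over $\C(\rho)$. By Faddeev's exact sequence and Tsen's theorem \cite[Chap.~6]{GS}, it is split. So the conic has a rational point, and $X_4$ is rational.

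\medskip
\emph{Order $3$.} Over $\C(b)$, the equation $t^3+ux^3=(u+y^3)(u+b^3y^3)$ defines a smooth del Pezzo surface of degree $1$ in $\proj(1,1,2,3)$. It contains three triples of $(-1)$-curves,
\[(u,t)=(0,\,jby^2),\qquad(-y^3,\,jxy),\qquad(-b^3y^3,\,jbxy),\qquad\text{where }j^3=1.\]
Two curves of the same triple have intersection number $2$, and two curves of different triples have intersection number $1$. The intersection matrix has rank $7$. A minimal model over $\C(b)$ has Picard number $\leq2$, hence $K^2\geq6$. It has a rational point, so it is rational over $\C(b)$ \cite[\S4]{Isk}. Putting $b=h(p)$, we see that $X_3$ is rational.

The curves $t=0$ form a non-isotrivial family of curves of genus $2$ over the $b$-line. On its relatively minimal model $T$, the divisor $K_{T/\proj^1}$ is big, by Arakelov's theorem. For general $h$ the base change is a smooth model of $D$. Its canonical class is numerically the pull-back of $K_{T/\proj^1}-\frac2{\deg h}T_b$, which is big when $\deg h$ is large. \qed

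\section{Final remarks}

The bound in Theorem \ref{teo1} has to grow very fast with the dimension. The use of Sylvester's sequence below is inspired by \cite{ETW}.

\begin{pro}
For every $k\geq1$ we have $N(2k)\geq2^{2^{k-1}}$.
\end{pro}
\begin{proof}
Let $s_0=2$ and $s_{j+1}=s_j(s_j-1)+1$. Put $m=s_0\cdots s_{k-1}=s_k-1\geq2^{2^{k-1}}$ and $a_j=m/s_j$, so that $1+\sum_{j<k}a_j=m$. Give $z$ the weight $1$, $t$ the weight $2$, and $x_j,y_j$ the weight $a_j$. Let $X$ be the weighted hypersurface
\[t^m=z^{2m}+\sum_{j<k}\big(x_j^{2s_j}+y_j^{2s_j}\big),\]
of dimension $2k$, and let $D=\{t=0\}$. Both punctured cones are smooth. If $e^{2\pi i\alpha}\neq1$ fixes a point of one of them, then $m\alpha\in\Z$. So it acts trivially on the equation, and its age at that point is at least the sum of fractional parts $\{\alpha\}+\sum\{a_j\alpha\}$, which is a positive integer. By the Reid--Tai criterion, $X$ and $D$ have canonical singularities, with canonical sheaves $\calo(-1)$ and $\calo(1)$. So $X$ is rationally connected, $D$ is of general type, and $\Ine(X,D)$ has an element of order $m$. For $k\geq2$ we have $m>2$, so this group is finite by Theorem \ref{teo1}. For $k=1$, recall that $N(2)=3$.
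\end{proof}

In the plane, the conic bundle of Theorem \ref{teo1} has a section, and this is why de Jonqui\`eres transformations appear. In higher dimension they are no longer sufficient.

\begin{pro}
For every $n\geq3$ there is a hypersurface $D\subset\proj^n$ of general type such that $\Ine(\proj^n,D)$ is infinite, and none of its non-trivial elements is conjugate to a transformation preserving the family of lines through a point.
\end{pro}
\begin{proof}
Let $X\subset\proj^{n-1}\times\proj^2$ be given by $x_0y_0^2+x_1y_1^2+x_2y_2^2=0$. It is a projective bundle over $\proj^2$, hence rational, and $X\to\proj^{n-1}$ is a conic bundle with no rational section. A general divisor $D\subset X$ of bidegree $(n,1)$ is a smooth double section. Its canonical sheaf is $\calo_D(1,0)$, so it is of general type, and $\Ine(X,D)$ is infinite.

Suppose that a non-trivial element of $\Ine(X,D)$ permutes the fibres of some conic bundle. As $D$ is not uniruled, it dominates the base, on which the element therefore acts trivially. So $D$ has degree at most $2$ over the base, and it is a double section since $X$ is rational. By the uniqueness in Theorem \ref{teo1}, this conic bundle is $X\to\proj^{n-1}$. It has no rational section, whereas the projection from a point has one.
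\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[Bir]{Bir} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BPV1]{BPV1} J. Blanc, I. Pan, T. Vust, \emph{Sur un th\'eor\`eme de Castelnuovo}, Bull. Braz. Math. Soc. 39 (2008).

\bibitem[BPV2]{BPV2} J. Blanc, I. Pan, T. Vust, \emph{On birational transformations of pairs in the complex plane}, Geom. Dedicata 139 (2009).

\bibitem[Cas]{Cas} G. Castelnuovo, \emph{Sulle trasformazioni cremoniane del piano che ammettono una curva fissa}, Rend. Accad. Lincei (1892).

\bibitem[DHP]{DHP} J.-P. Demailly, C. Hacon, M. P\u{a}un, \emph{Extension theorems, non-vanishing and the existence of good minimal models}, Acta Math. 210 (2013).

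\bibitem[ETW]{ETW} L. Esser, B. Totaro, C. Wang, \emph{Varieties of general type with doubly exponential asymptotics}, arXiv:2109.13383.

\bibitem[GS]{GS} P. Gille, T. Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge Univ. Press, 2006.

\bibitem[Iit]{Iit} S. Iitaka, \emph{Algebraic geometry}, Graduate Texts in Math. 76, Springer, 1982.

\bibitem[Isk]{Isk} V. A. Iskovskikh, \emph{Factorization of birational maps of rational surfaces from the viewpoint of Mori theory}, Russian Math. Surveys 51 (1996).

\bibitem[Kaw]{Kaw} Y. Kawamata, \emph{On the length of an extremal rational curve}, Invent. Math. 105 (1991).

\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem[KM]{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Pr1]{Pr1} Yu. Prokhorov, \emph{$\Q$-Fano threefolds of large Fano index, I}, Doc. Math. 15 (2010); arXiv:0812.1695.

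\bibitem[Pr2]{Pr2} Yu. Prokhorov, \emph{Fano threefolds of large Fano index and large degree}, Sb. Math. 204 (2013); arXiv:1010.3404.

\bibitem[Pr3]{Pr3} Yu. Prokhorov, \emph{On birational involutions of $\proj^3$}, Izv. Math. 77 (2013); arXiv:1206.4985.

\bibitem[PS]{PS} Yu. Prokhorov, C. Shramov, \emph{Jordan property for Cremona groups}, Amer. J. Math. 138 (2016).

\bibitem[Zha]{Zha} Q. Zhang, \emph{Rational connectedness of log $\Q$-Fano varieties}, J. Reine Angew. Math. 590 (2006).

\end{thebibliography}

\end{document}
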